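\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\tr{\operatorname{tr}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\Ai{\operatorname{Ai}}
\def\Zm{\mathcal{Z}}
\def\Pm{\mathcal{P}}
\def\D{\mathcal{D}}
\def\pf{\noindent{\bf Proof.} }

\begin{document}
\title{Determinantal probability measures for the O'Connell-Yor polymer and the KPZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Imamura and Sasamoto expressed the Laplace transform of the O'Connell-Yor partition function through a signed determinantal measure on $N$ particles. We replace it by a probability measure, the law of infinitely many non-colliding Brownian motions, and show that finitely many particles never suffice. We then extend the identity from one time to the whole process. The partition function is a Gaussian quadratic form of a random operator, whose eigenvalues are the exponentials of these Brownian motions and whose eigenvectors solve an explicit linear equation. In a scaling limit, the narrow wedge solution of the KPZ equation, as a process in space, is expressed in the same way through the Airy line ensemble. This extends the one-point identity of Borodin and Gorin to any number of points.
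\end{abstract}

\section{Introduction}
The subject of this paper is the semi-discrete directed polymer of O'Connell and Yor~\cite{OY}. Given independent standard Brownian motions $B_1,\dots,B_N$ and real drifts $a_1,\dots,a_N$, its partition function is
\begin{align}
Z_N(t)=\int_{0<s_1<\cdots<s_{N-1}<t}\exp\Big(\sum_{l=1}^N\big[B_l(s_l)-B_l(s_{l-1})+a_l(s_l-s_{l-1})\big]\Big)ds_1\cdots ds_{N-1},
\label{Z}
\end{align}
where $s_0=0$ and $s_N=t$. The inverse temperature is set to $1$, since other values follow by Brownian scaling. At zero temperature the free energy becomes a maximum over paths. For $a=0$ this maximum has the law of the largest eigenvalue of the Gaussian Unitary Ensemble (GUE)~\cite{Ba,GTW}, and as a process in $t$ it is the top curve of Dyson's Brownian motion~\cite{BJ,OY2}.

At finite temperature, exact formulas for the Laplace transform of $Z_N(t)$ were found in~\cite{O,BC}. Imamura and Sasamoto~\cite{IS} brought them close to the GUE picture by proving, for $a=0$,
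\begin{align}
\E\big[e^{-e^{-u}Z_N(t)}\big]=\int_{\R^N}\prod_{j=1}^Ndx_j\,f_F(x_j-u)\cdot W(x_1,\dots,x_N;t),\qquad f_F(x)=\frac1{e^x+1},
\label{IS}
\end{align}
where $W$ is a product of two determinants. Cafasso and Claeys~\cite{CC} extended~\eqref{IS} to general drifts and to the log-gamma and mixed polymers, and integrable equations for the associated Fredholm determinants appear in~\cite{BCJT}. Two features of the zero-temperature result are missing from these formulas. The measures are signed, and they describe the polymer at only one time.

We recover both features. For all $N$ and $a$ we construct non-colliding curves $x_1(t)>x_2(t)>\cdots$, which form a determinantal process with an explicit kernel, such that
\begin{align}
\E\big[e^{-e^{-u}Z_N(t)}\big]=\E\Big[\prod_{j=1}^\infty f_F(x_j(t)-u)\Big].
\label{one}
\end{align}
The expectation on the right is over a probability measure, and infinitely many particles are necessary (Theorem~\ref{thm1}). For any times $t_\alpha$ and any $\lambda_\alpha\ge0$ we then prove
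\begin{align}
\E\Big[\exp\Big(-\sum_{\alpha=1}^k\lambda_\alpha Z_N(t_\alpha)\Big)\Big]=\E\Big[\det\Big(1+\sum_{\alpha=1}^k\lambda_\alpha M(t_\alpha)\Big)^{-1}\Big].
\label{multi}
\end{align}
Here $M(t)$ is an operator on $\ell^2$ with eigenvalues $e^{x_j(t)}$. Given the curves, its eigenvectors perform a random rotation which mixes the $i$th and $j$th of them at rate $1/\big(4\sinh^2((x_i-x_j)/2)\big)$ (Theorem~\ref{thm2}). Finally we show that~\eqref{multi} holds for the KPZ equation, with space in place of time and the Airy line ensemble in place of the $x_j$ (Theorem~\ref{thm3}).

The closest earlier result is that of Borodin and Gorin~\cite{BG}. They rewrote the one-point formula for the KPZ equation~\cite{ACQ,SS} in the form~\eqref{one}, with the Airy point process on the right. One-point matchings of discrete models with Schur and periodic Schur measures were obtained in~\cite{Bo,IMS}. Our kernel has the same integrand as the kernel of~\cite{IS}, but one contour encloses all the poles of the Gamma functions. Such contours occur in~\cite{BCF}, and~\eqref{one} could presumably also be extracted from~\cite{BCF} or~\cite{IMS}. To our knowledge neither~\eqref{one} nor the multi-point identities have been stated before. For $N=1$ the curves $x_j$ are Ahn's edge limit of Brownian motion on $GL_n(\C)$~\cite{Ahn}, studied further in~\cite{AM,Mi}. General constructions of infinite Dyson systems are given in~\cite{KT,AL}.

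Our proof uses none of the exact formulas for the polymer. We take a Brownian motion $b(t)$ on triangular matrices of size $Nm$ and a Gaussian vector $g$, and compute $|b(t)g|^2$ in two ways. Splitting the coordinates into $N$ blocks gives the polymer as $m\to\infty$. Diagonalizing $b^*b$ gives Dyson's Brownian motion with drift. The second computation is in the spirit of Bougerol and Jeulin~\cite{BJ}. The idea that exponential functionals of Brownian motion arise from symmetric spaces of large dimension is due to Bougerol~\cite{Bou}. Eigenvector equations of the kind we use go back to~\cite{NRW}, and their link with random walks is the eigenvector moment flow of~\cite{BY}. In infinite dimension the main difficulty is to show that this random walk does not explode.

Sec.~\ref{s2} contains the single-time result and its proof. Sec.~\ref{s3} treats the eigenvectors and proves~\eqref{multi}. The limit to the KPZ equation is taken in Sec.~\ref{s4}, and Sec.~\ref{s5} lists what remains open. Three estimates are proved in the appendices.

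\section{Main result}\label{s2}
\subsection{Definition and result}
Let $p_t(x)=e^{-x^2/2t}/\sqrt{2\pi t}$.

\begin{definition}
Fix $z_0>\max_la_l$. Let $\Sigma_+=\{z_0+\rho e^{\pm\pi i/3}:\rho\ge0\}$ and $\Sigma_-=\{z_0+\rho e^{\pm4\pi i/5}:\rho\ge0\}$, both oriented upwards. For $s,t>0$ put
\begin{align}
K(s,x;t,y)=-1_{s>t}\,p_{s-t}(x-y)+\int_{\Sigma_-}\frac{dv}{2\pi i}\int_{\Sigma_+}\frac{dw}{2\pi i}\,\frac{e^{sw^2/2-wx}}{e^{tv^2/2-vy}}\,\frac{Q(w)}{Q(v)}\,\frac1{w-v},
\label{K}
\end{align}
where $Q(z)=\prod_{l=1}^N\Gamma(z-a_l)^{-1}$. The singularity at $w=v=z_0$ is integrable.
\end{definition}

\begin{theorem}\label{thm1}
For every $t>0$ there is a determinantal point process $x_1(t)>x_2(t)>\cdots$ on $\R$ with kernel $K(t,\cdot\,;t,\cdot)$, and~\eqref{one} holds for all $u\in\R$. Equivalently,
\begin{align}
Z_N(t)\overset{d}{=}\sum_{j\ge1}e^{x_j(t)}E_j,
\end{align}
where the $E_j$ are standard exponential variables, independent of each other and of the points. Any point process which satisfies~\eqref{one} for all $u$ has infinitely many points almost surely.
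\end{theorem}

\noindent{\bf Remark.} For $a=0$ and $s=t$, keeping only the residue at $v=0$ in~\eqref{K} gives the kernel of the signed measure $W$, up to transposition. Thus the poles at $-1,-2,\dots$ restore positivity without changing the expectation in~\eqref{one}. The last assertion shows that $W$ takes negative values for every $N$ and $t$.

\subsection{Proof}
Let $H(t)$ be an $n\times n$ Hermitian Brownian motion, normalized by $dH_{ij}dH_{kl}=\delta_{il}\delta_{jk}dt$. For $\nu\in\R^n$, \emph{Dyson's Brownian motion with drift $\nu$} is the process of decreasingly ordered eigenvalues of $H(t)+t\operatorname{diag}(\nu)$. By Girsanov's theorem and the Harish-Chandra--Itzykson--Zuber integral, its law on $[0,\tau]$ has the density
\begin{align}
\text{const}\cdot\det\big(e^{\nu_jx_i(\tau)}\big)_{i,j=1}^n\Big/\prod_{i<j}\big(x_i(\tau)-x_j(\tau)\big)
\label{hc}
\end{align}
with respect to the case $\nu=0$. Here and below, coinciding $\nu_j$ are treated by continuity.

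Let $\eta(t)$ be the lower triangular matrix with $\eta_{ij}=H_{ij}$ for $i>j$ and $\eta_{ii}=(H_{ii}+\nu_it)/2+t/8$. Define $b$ by the It\^o equation $db=d\eta\,b$, $b(0)=1$, and put $S=b^*b$. Then $b_{ii}^2=e^{H_{ii}+\nu_it}$, and It\^o's formula gives
\begin{align}
dS=b^*(dH+\Lambda\,dt)\,b,\qquad\Lambda=\operatorname{diag}(\Lambda_i),\qquad\Lambda_i=\nu_i+n-i+\tfrac12.
\label{dS}
\end{align}
Let $x_1\ge\dots\ge x_n$ be the logarithms of the eigenvalues of $S$. Note that $b_{ii}^2=d_i(S)$, where
\begin{align}
d_i(S)=\min\{v^*Sv:\ v_i=1,\ v_k=0\text{ for }k<i\}.
\label{piv}
\end{align}

The choice $\nu^0_i=i-n-1/2$ gives $\Lambda=0$. Then $S$ is the diffusion with no drift and $dS_{ij}dS_{kl}=S_{il}S_{kj}dt$, which is $e^{-nt/2}$ times the Brownian motion on positive definite matrices. Its law is invariant under unitary conjugation, and $x$ is Dyson's Brownian motion with drift $\nu^0$~\cite{JO}. The next lemma passes to general $\nu$ (compare~\cite{BJ}).

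\begin{lemma}\label{lemrad}
Let $k$ be an independent Haar unitary matrix. The law of $(k^*S(t)k)_{t\le\tau}$ has the density $e^{-c\tau}\Phi(x(\tau))$ with respect to the case $\nu=\nu^0$, where $c$ is a constant and
\begin{align}
\Phi(x)=\int_{U(n)}\prod_{i=1}^nd_i\big(k\operatorname{diag}(e^{x_1},\dots,e^{x_n})k^*\big)^{\Lambda_i}dk.
\label{Phi}
\end{align}
The process $x$ is Dyson's Brownian motion with drift $\nu$.
\end{lemma}

\pf Since $\Lambda_i=\nu_i-\nu_i^0$, Girsanov's theorem shows that the law of $S$ has the density $e^{-c\tau}\prod_id_i(S(\tau))^{\Lambda_i}$. Averaging over $k$ and using the invariance of the reference law gives the first claim.

The Gelfand-Naimark formula for the spherical functions of $GL_n(\C)$~\cite[Ch.~IV, \S5]{He} evaluates~\eqref{Phi} as a constant times $\det(e^{(\Lambda_j+j-1)x_i})/\prod_{i<j}(e^{x_i}-e^{x_j})$. Since $\Lambda_j+j-1=\nu_j+n-1/2$, this is a constant times $\det(e^{\nu_jx_i})/\det(e^{\nu_j^0x_i})$. The second claim now follows from~\eqref{hc}.\qed

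\smallskip
We now take $n=Nm$ and
\begin{align}
\nu_{(l-1)m+p}=a_l-m+p,\qquad1\le l\le N,\quad1\le p\le m,
\label{nu}
\end{align}
and write $x^{(m)}_i=x_i-N\log m$. Let $g$ be an independent vector of independent complex Gaussian variables with mean zero and $\E|g_i|^2=1$. In this section and the next, $C$ denotes constants independent of $m$.

\begin{lemma}\label{lemblock}
There is a copy of the process $Z_N$, on the same probability space, such that for every $\tau>0$
\begin{align}
\sup_{t\le\tau}\E\big|m^{-N}g^*S(t)g-Z_N(t)\big|^2\le C/m.
\end{align}
\end{lemma}

\pf Split $bg$ into $N$ consecutive blocks $y_1,\dots,y_N\in\C^m$, and split $H$ accordingly into blocks $H^{lk}$. Put $R_l=|y_l|^2$ and $V_l=R_1+\dots+R_l$. The upper left $lm\times lm$ corner of $b$ is the same model in dimension $lm$. For this corner, the entries of $\Lambda$ in the $k$th block all equal $a_k+1/2+(l-k)m$. Applying~\eqref{dS} to $V_l$ and $V_{l-1}$ and subtracting, we get
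\begin{align}
dR_l=y_l^*dH^{ll}y_l+2\Re\sum_{k<l}y_l^*dH^{lk}y_k+\big((a_l+\tfrac12)R_l+mV_{l-1}\big)dt.
\end{align}
The first term is $R_l\,dB_l$, where $B_1,\dots,B_N$ are independent standard Brownian motions by L\'evy's theorem. The second has quadratic variation $2R_lV_{l-1}dt$. Hence $Y_l=m^{-l}R_l$, with $Y_0=0$, satisfies
\begin{align}
dY_l=Y_l\,dB_l+\big((a_l+\tfrac12)Y_l+Y_{l-1}\big)dt+\sum_{k\le l-2}m^{k-l+1}Y_k\,dt+dN_l,
\end{align}
where $N_l$ is a martingale with $d\langle N_l\rangle=2Y_l\sum_{k<l}m^{k-l}Y_k\,dt$. Also $\E|Y_l(0)-\delta_{l1}|^2\le C/m$.

The partition functions $Z_1,\dots,Z_N$ built from these $B_l$ solve the same system without the last two terms, with $Z_l(0)=\delta_{l1}$. Gronwall's lemma gives first $\E Y_l(t)^2\le C$ and then $\E|Y_l(t)-Z_l(t)|^2\le C/m$. Finally $m^{-N}g^*Sg=\sum_lm^{l-N}Y_l$.\qed

\begin{lemma}\label{lemker}
The process $x^{(m)}$ is determinantal in space and time. Its kernel $K_m$ is given by~\eqref{K} with $Q$ replaced by
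\begin{align}
Q_m(z)=\prod_{l=1}^N\frac{(z-a_l)(z-a_l+1)\cdots(z-a_l+m-1)}{(m-1)!\,m^{z-a_l}}.
\end{align}
As $m\to\infty$, $K_m-K\to0$ locally uniformly in all four variables.
\end{lemma}

\pf Suppose that the $\nu_j$ are distinct, and let $P_j$ be the polynomial of degree $n-1$ with $P_j(\nu_k)=\delta_{jk}$. Put
\begin{align}
\phi_j(y;t)=e^{\nu_jy-\nu_j^2t/2},\qquad\psi_j(x;s)=\int_{i\R}\frac{dw}{2\pi i}\,e^{sw^2/2-wx}P_j(w).
\end{align}
Then $\int e^{zx}\psi_j(x;s)dx=e^{sz^2/2}P_j(z)$, so the two families are biorthonormal. By~\eqref{hc}, the joint density of $x$ at several times is proportional to a product of Karlin-McGregor determinants, with the determinant of the $\psi_j$ at the first time and that of the $\phi_j$ at the last. The Eynard-Mehta theorem~\cite{EM} gives the kernel
\begin{align}
-1_{s>t}\,p_{s-t}(x-y)+\sum_j\psi_j(x;s)\phi_j(y;t).
\end{align}
The sum is the sum of the residues at $v=\nu_j$ in~\eqref{K}, with $Q(z)$ replaced by $\prod_j(z-\nu_j)$. The Gaussian factors allow us to deform the contours to $\Sigma_\pm$. The shift by $N\log m$ produces $Q_m$.

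Gauss' formula gives $Q_m\to Q$. For domination, put $\zeta=z-z_0$ and $r_j=z_0-\nu_j$, so that
\begin{align}
\frac{Q_m(z)}{Q_m(z_0)}=e^{\zeta(\sum_j1/r_j-N\log m)}\prod_j(1+\zeta/r_j)e^{-\zeta/r_j}.
\end{align}
The quantity $\sum_j1/r_j-N\log m$ is bounded. For $|\arg\zeta|\le4\pi/5$ we have $\big|\log|(1+\zeta)e^{-\zeta}|\big|\le C\min(|\zeta|,|\zeta|^2)$. Thus $\big|\log|Q_m(z)|\big|\le C(1+|\zeta|)\log(2+|\zeta|)$ on $\Sigma_\pm$, and the Gaussian factors dominate.\qed

\smallskip
We also need control of the particles far from the edge. Let $\bar f=1-f_F$ and
\begin{align}
n_m(t,\ell)=\sum_j\bar f\big(x_j^{(m)}(t)+\ell\big),\qquad\Theta_m(t)=\sup_{\ell\ge1}\frac{n_m(t,\ell)}{\ell}.
\end{align}

\begin{lemma}\label{lembd}
Uniformly in $m$, in $\theta\in(0,2]$ and in $t$ in a compact subset of $(0,\infty)$,
\begin{align}
\E\sum_je^{\theta x_j^{(m)}(t)}\le C/\theta,\qquad\E\,\Theta_m(t)\le C.
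\end{align}
\end{lemma}

The proof is in Appendix~\ref{A}.

\smallskip
\noindent{\bf Proof of Theorem~\ref{thm1}.} If the kernels of determinantal processes converge locally uniformly, the processes converge in law to a simple determinantal process with the limiting kernel. Indeed their Laplace functionals are Fredholm series, which are dominated by Hadamard's inequality. So Lemma~\ref{lemker} gives a process $x(t)$ with kernel $K(t,\cdot\,;t,\cdot)$.

Lemma~\ref{lembd} with $\theta=1/2$ and $\theta=2$ gives
\begin{align}
\E\sum_je^{x_j^{(m)}(t)}\,1_{|x_j^{(m)}(t)|>A}\le Ce^{-A/2},
\label{tail}
\end{align}
and Fatou's lemma gives the same bound for the limit. Integrating over $g$, we have
\begin{align}
\E\exp\big(-e^{-u}m^{-N}g^*S(t)g\big)=\E\prod_jf_F\big(x_j^{(m)}(t)-u\big).
\end{align}
The left side converges by Lemma~\ref{lemblock}. The right side converges by~\eqref{tail}, since $-\log f_F(x)\le e^x$. This proves~\eqref{one}.

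By Jensen's inequality in~\eqref{Z}, $Z_N(t)$ is at least the exponential of a Gaussian variable. It therefore has all negative moments, and $\E e^{-\lambda Z_N(t)}=O(\lambda^{-r})$ as $\lambda\to\infty$ for every $r$. Suppose that a process satisfying~\eqref{one} is finite with positive probability. Then for some $k$ and $A$, with a probability $\epsilon>0$, it has at most $k$ points, all below $A$. This gives $\E e^{-\lambda Z_N(t)}\ge\epsilon(1+\lambda e^A)^{-k}$, a contradiction.\qed

\section{Dynamics of the eigenvectors}\label{s3}
\subsection{Definition and result}
An \emph{ensemble} on an open interval $J$ is a finite or infinite random sequence of continuous functions $x_1>x_2>\cdots$ such that $\E\sum_ie^{x_i(t)}$ is locally bounded in $t$. For $i\ne j$ put
\begin{align}
\sigma_{ij}(t)=\frac1{2\sinh\big((x_i(t)-x_j(t))/2\big)},\qquad c_{ij}=\sigma_{ij}^2,
\end{align}
and set $\sigma_{ii}=c_{ii}=0$. Since $c_{ij}=e^{x_j-x_i}/(1-e^{x_j-x_i})^2$, each total rate $\sum_jc_{ij}(t)$ is locally integrable.

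\begin{definition}
Given $x$, let $I(t)$ be the Markov chain which jumps from $i$ to $j$ at rate $c_{ij}(t)$. Let $q_L(i;s,t)$ be the probability that this chain, started from $i$ at time $s$, leaves $\{1,\dots,L\}$ by time $t$. The ensemble is \emph{conservative} if, for all $i$ and $s<t$, $q_L(i;s,t)\to0$ almost surely as $L\to\infty$.

Let $\xi_{ij}=\overline{\xi_{ji}}$, $i<j$, be independent complex Brownian motions with $d\xi_{ij}d\xi_{ji}=dt$, independent of $x$. For $t\ge s$ let $U^L(t,s)$ be the $L\times L$ solution matrix of the linear system
\begin{align}
d\alpha_i=\sum_{j\le L}\Big(\sigma_{ij}\alpha_j\,d\xi_{ij}-\frac12c_{ij}\alpha_i\,dt\Big),\qquad1\le i\le L.
\label{flow}
\end{align}
\end{definition}

It\^o's formula and $\sigma_{ji}=-\sigma_{ij}$ show that $U^L$ is unitary. We regard $\C^L$ as a subspace of $\ell^2$, with standard basis $\mathbf e_i$.

\begin{lemma}\label{lemcouple}
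For $i\le L\le L'$,
\begin{align}
\E\big[\|U^L(t,s)\mathbf e_i-U^{L'}(t,s)\mathbf e_i\|^2\,\big|\,x\big]\le2q_L(i;s,t).
\end{align}
\end{lemma}

\pf Call the two vectors $\alpha$ and $\alpha'$, and put $\pi_j=\E[\overline{\alpha_j}\alpha_j'\,|\,x]$ for $j\le L$. By It\^o's formula,
\begin{align}
\frac{d\pi_j}{dt}=\sum_{k\le L}c_{jk}(\pi_k-\pi_j)-\frac12\sum_{L<k\le L'}c_{jk}\pi_j.
\end{align}
This is the forward equation of the chain on $\{1,\dots,L\}$ with a killing rate that is at most the exit rate of $I$. Hence $\sum_j\pi_j\ge1-q_L$. The left side of the claim equals $2-2\sum_j\pi_j$.\qed

\smallskip
Fix a terminal time $\tau\in J$. For a conservative ensemble, Lemma~\ref{lemcouple} shows that
\begin{align}
u_i(t)=\lim_{L\to\infty}U^L(\tau,t)\mathbf e_i,\qquad t\le\tau,
\end{align}
exists in mean square. For each $t$ these vectors are almost surely orthonormal. For an ensemble of $n$ curves we simply take $L=n$. Let $g=(g_1,g_2,\dots)$ be an independent sequence of standard complex Gaussian variables, and define
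\begin{align}
M(t)=\sum_ie^{x_i(t)}u_i(t)u_i(t)^*,\qquad Y_x(t)=\sum_ie^{x_i(t)}\big|\langle u_i(t),g\rangle\big|^2,
\label{M}
\end{align}
where $\langle u,g\rangle=\sum_k\overline{u_k}g_k$. The operator $M(t)$ is positive and of trace class. Integration over $g$ gives
\begin{align}
\E\exp\Big(-\sum_\alpha\lambda_\alpha Y_x(t_\alpha)\Big)=\E\det\Big(1+\sum_\alpha\lambda_\alpha M(t_\alpha)\Big)^{-1}.
\label{gauss}
\end{align}

\begin{theorem}\label{thm2}
There is an ensemble $x$ on $(0,\infty)$ which is determinantal in space and time with kernel~\eqref{K}. It is conservative. For every $\tau>0$, the processes $Z_N$ and $Y_x$ have the same finite-dimensional distributions on $(0,\tau]$. In particular~\eqref{multi} holds for all $t_1,\dots,t_k\in(0,\tau]$ and $\lambda_1,\dots,\lambda_k\ge0$.
\end{theorem}

\subsection{Finite systems and their limits}
\begin{lemma}\label{lemfin}
In the setting of Lemma~\ref{lemrad}, the processes $g^*S(t)g$ and $Y_x(t)$ have the same finite-dimensional distributions on $(0,\tau]$. In the filtration of $x$, the eigenvalues $y_i=e^{x_i}$ satisfy
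\begin{align}
dy_i=y_i\,d\beta_i+\Big(\sum_{j\ne i}\frac{y_iy_j}{y_i-y_j}+\delta_iy_i\Big)dt,\qquad\delta_i\ge\Lambda_*:=\min_j\Lambda_j,
\label{dy}
\end{align}
where the $\beta_i$ are independent standard Brownian motions.
\end{lemma}

\pf First let $\nu=\nu^0$, and work after a time $s>0$, so that the spectrum is simple. Let $v_i$ be orthonormal eigenvectors of $S$. The vectors $bv_i/\sqrt{y_i}$ are orthonormal, so~\eqref{dS} gives $v_i^*dS\,v_j=\sqrt{y_iy_j}\,d\xi_{ij}$ for a Hermitian Brownian motion $\xi$. Second-order perturbation theory, with the usual choice of phases as in~\cite{NRW,BY}, gives
\begin{align}
dy_i=y_i\,d\xi_{ii}+\sum_{j\ne i}\frac{y_iy_j}{y_i-y_j}dt,\qquad dv_i=\sum_j\Big(\sigma_{ij}v_j\,d\xi_{ji}-\frac12c_{ij}v_i\,dt\Big).
\end{align}
Here we used $\sqrt{y_iy_j}/(y_i-y_j)=\sigma_{ij}$. The first equation determines $x$ from $x(s)$ and the diagonal of $\xi$. Hence the off-diagonal part of $\xi$ is independent of $x$.

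The coordinates $\alpha_i=v_i^*g$ solve~\eqref{flow} with $L=n$. Therefore $\alpha_i(t)=\langle U^n(\tau,t)\mathbf e_i,\alpha(\tau)\rangle$, and $\alpha(\tau)$ is a standard Gaussian vector independent of $(x,\xi)$. Since $g^*Sg=\sum_iy_i|\alpha_i|^2$, the first claim holds for $\nu^0$, even conditionally on $x$.

For general $\nu$, replacing $S$ by $k^*Sk$ does not change the joint law of $x$ and $g^*Sg$. The density in Lemma~\ref{lemrad} depends only on $x$. So the conditional law given $x$ is unchanged, and the first claim follows.

Girsanov's theorem gives~\eqref{dy} with $\delta_i=\partial_{x_i}\log\Phi$. By~\eqref{piv}, each $d_j(S)$ is increasing in $S$, and $\prod_jd_j(S)=\det S$. Thus $\Phi(x)e^{-\Lambda_*\sum_jx_j}$ is nondecreasing in each $x_i$, which means $\delta_i\ge\Lambda_*$.\qed

\smallskip
The next proposition is used both here and for the KPZ equation. It relies on the following result of Corwin and Hammond~\cite[Proposition~3.6]{CH}. Suppose that non-intersecting line ensembles have the Brownian Gibbs property and converge in finite-dimensional distributions, and that at each fixed time the limiting points are almost surely distinct. Then they converge in law, each curve uniformly on compact sets, to a continuous non-intersecting ensemble. (By Brownian scaling, the margin in time required in~\cite{CH} can be taken arbitrarily small.)

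\begin{proposition}\label{proplim}
Let $x^{(r)}$, $r=1,2,\dots$, be finite Dyson Brownian motions with drifts, each translated in time and shifted by an affine function of time, on intervals which increase to $J$. Assume the following for all $s,t\in J$.
\begin{enumerate}
\item[(a)] After a conjugation, their kernels converge to $\mathcal K(s,x;t,y)$ locally uniformly in $x,y$.
\item[(b)] $\E\sum_ie^{x_i^{(r)}(t)}$ converges to $\int e^y\mathcal K(t,y;t,y)dy$, and is bounded uniformly for large $r$ and $t$ in a compact set.
\item[(c)] The point process with kernel $\mathcal K(t,\cdot\,;t,\cdot)$ has infinitely many points almost surely.
\end{enumerate}
Then there is an ensemble $x$ with kernel $\mathcal K$, and a coupling in which $q_L^{(r)}(i;s,t)\to q_L(i;s,t)$ in probability for all $L,i,s,t$. If $x$ is conservative, then $Y_{x^{(r)}}\to Y_x$ in finite-dimensional distributions.
\end{proposition}

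\pf By (a), the point processes at finitely many times converge jointly, and the limits are simple. By (b) no point escapes to $+\infty$, and by (c) no labelled point escapes to $-\infty$. So the labelled points converge in law. The Brownian Gibbs property holds by~\eqref{hc} and is preserved by affine shifts. By~\cite{CH} and Skorokhod's theorem, we may assume that each curve converges locally uniformly, almost surely, to a curve of a non-intersecting family $x$. With the convention $e^{x_i^{(r)}}=0$ for absent curves, (b) and Scheff\'e's lemma give
\begin{align}
\E\sum_i\big|e^{x_i^{(r)}(t)}-e^{x_i(t)}\big|\to0.
\label{scheffe}
\end{align}
By bounded convergence this also holds after integration over a compact set of times.

For fixed $L$, the rates $c_{jk}^{(r)}$ with $j,k\le L$ converge locally uniformly. For $j\le L<k$ we have $c_{jk}^{(r)}\le\Xi\,e^{x_k^{(r)}}$ on a compact time interval, with a finite random $\Xi$ independent of $k$ and of large $r$. So by~\eqref{scheffe} the exit rates $\sum_{k>L}c^{(r)}_{jk}$ converge in $L^1(dt)$, in probability. Hence $q_L^{(r)}\to q_L$ in probability.

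Now use the same $\xi$ and $g$ for all the ensembles. For fixed $L$ the coefficients of~\eqref{flow} converge uniformly, so the matrices $U^L(\tau,t)$ converge in probability. If $x$ is conservative, Lemma~\ref{lemcouple} and the convergence of $q_L^{(r)}$ give $\|u_i^{(r)}(t)-u_i(t)\|\to0$ in probability, on letting first $r\to\infty$ and then $L\to\infty$. Averaging over $g$ only, we have
\begin{align}
\E_g\big|Y_{x^{(r)}}(t)-Y_x(t)\big|\le\sum_i\big|e^{x_i^{(r)}(t)}-e^{x_i(t)}\big|+2\sum_ie^{x_i(t)}\|u_i^{(r)}(t)-u_i(t)\|.
\end{align}
The right side tends to $0$ in probability.\qed

\subsection{Absence of explosion}
\noindent{\bf Proof of Theorem~\ref{thm2}.} The processes $x^{(m)}$ satisfy (a) by Lemma~\ref{lemker}, (b) by Lemma~\ref{lembd} and~\eqref{tail}, and (c) by Theorem~\ref{thm1}. This gives the ensemble $x$. Once it is known to be conservative, the theorem follows from Lemmas~\ref{lemblock} and~\ref{lemfin}, Proposition~\ref{proplim} and~\eqref{gauss}.

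Fix $i$ and $0<s<\tau$, and let $I$ be the chain of $x^{(m)}$ started from $i$ at time $s$. Since $q_L$ decreases in $L$ and $\E q_L=\lim_m\E q_L^{(m)}$, it is enough to prove that $\sup_{s\le t\le\tau}I(t)$ is tight in $m$. We follow the resolvent along a characteristic curve, a standard device for Dyson's Brownian motion (see e.g.~\cite{HL}).

Put $y_j=e^{x_j^{(m)}}$. These satisfy~\eqref{dy}, and by~\eqref{nu} we have $\Lambda_*\ge-A$ for a constant $A\ge0$ independent of $m$. For $\ell_0\ge1$ define $\ell(t)$ by
\begin{align}
\ell'(t)=n_m(t,\ell(t))+A,\qquad\ell(s)=\ell_0.
\end{align}
Put $\epsilon=e^{-\ell}$ and $r_j=1/(y_j+\epsilon)$, so that $n_m(t,\ell)=\sum_jy_jr_j$. Consider $F=\epsilon r_I\in(0,1)$.

Let $\mathcal L$ be the generator of the pair $(y,I)$, with $\epsilon$ held fixed. Using $c_{Ij}=y_Iy_j/(y_I-y_j)^2$ and $r_j-r_I=(y_I-y_j)r_Ir_j$, we find
\begin{align}
\mathcal Lr_I&=y_I^2r_I^3-\delta_Iy_Ir_I^2+\sum_{j\ne I}\Big(-\frac{y_Iy_j}{y_I-y_j}r_I^2+c_{Ij}(r_j-r_I)\Big)\notag\\
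&=y_Ir_I^2\Big(\sum_jy_jr_j-\delta_I\Big).
\end{align}
Also $\partial F/\partial\ell=-\epsilon y_Ir_I^2$. The drift of $F$ is therefore $\epsilon y_Ir_I^2(-\delta_I-A)\le0$, and $F$ is a bounded supermartingale. Hence
\begin{align}
\text{Prob}\Big(\sup_{s\le t\le\tau}F(t)\ge\tfrac12\Big)\le2\,\E f_F\big(x_i^{(m)}(s)+\ell_0\big).
\end{align}
Since $x_i^{(m)}(s)$ is tight, the right side is uniformly small for large $\ell_0$.

Outside this event $y_{I(t)}(t)>e^{-\ell(\tau)}$ for all $t\in[s,\tau]$. As the $y_j$ are decreasing in $j$,
\begin{align}
I(t)\le\sum_j\frac{y_j(t)}{y_{I(t)}(t)}\le e^{\ell(\tau)}\sup_{t\le\tau}m^{-N}\tr S(t).
\end{align}
Both factors on the right are tight. For the first, $\ell(\tau)\le\ell_0\exp\int_s^\tau(\Theta_m(t)+A)dt$, and Lemma~\ref{lembd} applies. For the second, $e^{At}\tr S(t)$ is a submartingale by~\eqref{dS}, and $\E\,m^{-N}\tr S(\tau)\le C$, so Doob's inequality applies.\qed

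\section{The scaling limit to the KPZ equation}\label{s4}
\subsection{The KPZ equation and the Airy line ensemble}
Let $\Zm(T,X)$ solve the stochastic heat equation
\begin{align}
\partial_T\Zm=\tfrac12\partial_X^2\Zm+\Zm\,\dot{\mathcal W},\qquad\Zm(0,X)=\delta(X),
\end{align}
where $\dot{\mathcal W}$ is space-time white noise. Then $\log\Zm$ is the narrow wedge solution of the KPZ equation. Let $\mathcal A_1>\mathcal A_2>\cdots$ be the stationary Airy line ensemble~\cite{PS,CH}. Fix $T>0$, put $\gamma=(T/2)^{1/3}$, and define
\begin{align}
\Pm_i(X)=\gamma\,\mathcal A_i\Big(\frac X{2\gamma^2}\Big)-\frac{X^2}{2T}-\frac T{24}.
\end{align}
The Airy kernel satisfies $\int e^{\gamma x}K_{\Ai}(x,x)dx=e^{\gamma^3/12}/(2\sqrt\pi\gamma^{3/2})$ (see~\cite{BG}). This gives $\E\sum_ie^{\Pm_i(X)}=p_T(X)$, so $\Pm$ is an ensemble on $\R$.

\begin{theorem}\label{thm3}
The ensemble $\Pm$ is conservative. For every $\tau\in\R$, the processes $\Zm(T,\cdot)$ and $Y_\Pm$ have the same finite-dimensional distributions on $(-\infty,\tau]$. In particular, for $X_\alpha\le\tau$ and $\lambda_\alpha\ge0$,
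\begin{align}
\E\Big[\exp\Big(-\sum_{\alpha=1}^k\lambda_\alpha\Zm(T,X_\alpha)\Big)\Big]=\E\Big[\det\Big(1+\sum_{\alpha=1}^k\lambda_\alpha M(X_\alpha)\Big)^{-1}\Big],
\end{align}
where $M$ is the operator~\eqref{M} built from $\Pm$.
\end{theorem}

The case $k=1$ is the identity of Borodin and Gorin~\cite{BG}.

\subsection{Convergence of the kernel}
Take $a=0$, and put
\begin{align}
t_N=\sqrt{TN},\qquad\kappa_N(X)=N+\frac{t_N+X}2+X\sqrt{\frac NT}+\frac N2\log\frac TN.
\end{align}
By~\cite[Corollary~1.7]{Ni}, in the sense of finite-dimensional distributions in $X$,
\begin{align}
e^{-\kappa_N(X)}Z_N(t_N+X)\Longrightarrow\Zm(T,X).
\label{nica}
\end{align}
In the variables of $\Pm$, and up to conjugation, the extended Airy kernel has the usual double integral form
\begin{align}
\mathcal K(X,x;Y,y)=-1_{X>Y}\,p_{X-Y}(x-y)+\int\frac{d\zeta'}{2\pi i}\int\frac{d\zeta}{2\pi i}\,\frac{e^{G(\zeta)+X\zeta^2/2-\zeta x}}{e^{G(\zeta')+Y\zeta'^2/2-\zeta'y}}\,\frac1{\zeta-\zeta'}.
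\label{KA}
\end{align}
Here $G(\zeta)=T\zeta^3/6-T\zeta/24$, and $\zeta$ and $\zeta'$ run over $\Sigma_+-z_0$ and $\Sigma_--z_0$ respectively.

\begin{lemma}\label{lemsaddle}
After a conjugation, $K(t_N+X,x+\kappa_N(X);t_N+Y,y+\kappa_N(Y))$ converges to $\mathcal K(X,x;Y,y)$ as $N\to\infty$, locally uniformly in $x,y$.
\end{lemma}

\begin{lemma}\label{lemairy}
The ensemble $\Pm$ is conservative.
\end{lemma}

These are proved in Appendices~\ref{B} and~\ref{C}.

\smallskip
\noindent{\bf Proof of Theorem~\ref{thm3}.} Consider the finite ensembles $x_i^{(m)}(t_N+X)-\kappa_N(X)$ for $|X|<t_N/2$. By Lemmas~\ref{lemblock} and~\ref{lemker} we can choose $m=m(N)$ so large that two errors are at most $1/N$ on this interval. The first is the difference between the conjugated kernel and the one in Lemma~\ref{lemsaddle}, for $|x|,|y|\le N$. The second is the $L^2$ distance between $e^{-\kappa_N(X)}m^{-N}g^*S(t_N+X)g$ and the left side of~\eqref{nica}.

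We apply Proposition~\ref{proplim} to this sequence. Condition (a) is Lemma~\ref{lemsaddle}, and (c) holds for the Airy point process. For (b), note that $\E\tr S=\E\,g^*Sg$ and $\E Z_N(t)=e^{t/2}t^{N-1}/(N-1)!$. By Stirling's formula, $e^{-\kappa_N(X)}\E Z_N(t_N+X)\to p_T(X)$ locally uniformly, as required.

The limiting ensemble is $\Pm$, which is conservative by Lemma~\ref{lemairy}. Subtracting $\kappa_N$ from all curves leaves the $\sigma_{ij}$ unchanged and multiplies $Y_x$ by $e^{-\kappa_N}$. So Lemma~\ref{lemfin} and~\eqref{nica} identify $Y_\Pm$ with $\Zm(T,\cdot)$.\qed

\section{Conclusion}\label{s5}
The signed measure in~\eqref{IS} can be replaced by the law of an infinite Dyson system, and by no finite point process. Together with its eigenvector flow, this system describes the polymer at all times. The Airy line ensemble describes the spatial profile of the KPZ equation in the same way.

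For $k\ge2$, the right side of~\eqref{multi} is the expectation of a random determinant which involves the eigenvectors. We have not reduced it to a deterministic Fredholm determinant. We have also not treated the joint law at different times $T$ of the KPZ equation, or the log-gamma and mixed polymers of~\cite{CC}.

\appendix
\section{Proof of Lemma~\ref{lembd}}\label{A}
The formulas for $\phi_j$ and $\psi_j$ in the proof of Lemma~\ref{lemker} give
\begin{align}
\E\sum_je^{\theta x_j^{(m)}(t)}=\frac{e^{t\theta^2/2}}\theta\oint\frac{dv}{2\pi i}\,F(v),\qquad F(v)=e^{t\theta v}m^{-N\theta}\prod_j\Big(1+\frac\theta{v-\nu_j}\Big).
\end{align}
We take as contour the boundary of $\{\Re v\le\max_la_l+4,\ |\Im v|\le4\}$. On it $|v-\nu_j|\ge4$ and $\sum_j|v-\nu_j|^{-2}\le C$. Thus
\begin{align}
F(v)=\exp\big(\theta[tv+s(v)-N\log m]+O(\theta^2)\big),\qquad s(v)=\sum_j\frac1{v-\nu_j}.
\end{align}
We have $|\Im s(v)|\le C$. Discarding the terms with $\nu_j>\Re v$, we also have $\Re s(v)\le N\log m+C$. It follows that
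\begin{align}
|F(v)|\le Ce^{t\theta\Re v},\qquad|\Im F(v)|\le C\theta e^{t\theta\Re v}.
\end{align}
The vertical part of the contour contributes $O(1)$. Since $F(\bar v)=\overline{F(v)}$, the two horizontal parts together contribute $-\pi^{-1}\int\Im F(r+4i)\,dr=O(1)$. This proves the first bound.

For $\ell\ge1$ we have $\bar f(x)\le e^{x/\ell}$, so the first bound with $\theta=1/\ell$ gives $\E\,n_m(t,\ell)\le C\ell$. By Lemma~\ref{lemrad}, $n_m(t,\ell)$ has the law of $\tr\bar f(H(t)+D)$ for a deterministic diagonal matrix $D$. The Gaussian Poincar\'e inequality and $(\bar f')^2\le\bar f$ give
\begin{align}
\operatorname{Var}n_m(t,\ell)\le t\,\E\,n_m(t,\ell)\le C\ell.
\end{align}
Since $n_m$ is increasing in $\ell$,
\begin{align}
\Theta_m(t)\le2\sup_{k\ge0}2^{-k}n_m(t,2^k)\le C+2\sum_{k\ge0}2^{-k}\big|n_m(t,2^k)-\E\,n_m(t,2^k)\big|.
\end{align}
The $k$th term has expectation at most $C2^{-k/2}$, which proves the second bound.\qed

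\section{Proof of Lemma~\ref{lemsaddle}}\label{B}
Put $r=\sqrt{N/T}$ and $z_0=r+1/2$, so that $\kappa_N(X)=\kappa_N(0)+z_0X$. Let
\begin{align}
F(z)=t_Nz^2/2-N\log\Gamma(z)-\kappa_N(0)z,\qquad G_N(\zeta)=F(z_0+\zeta)-F(z_0).
\end{align}
Substitute $w=z_0+\zeta$ and $v=z_0+\zeta'$ in~\eqref{K}. The kernel in the lemma becomes $e^{-z_0(x-y)-z_0^2(X-Y)/2}$ times the expression~\eqref{KA} with $G_N$ in place of $G$. This prefactor, which is the same for the heat kernel term, is the conjugation.

The Weierstrass product for $\Gamma$ gives
\begin{align}
G_N(\zeta)=F'(z_0)\zeta+\frac{F''(z_0)}2\zeta^2+N\sum_{k\ge0}h\Big(\frac\zeta{z_0+k}\Big),\qquad h(z)=\log(1+z)-z+\frac{z^2}2.
\end{align}
Stirling's series gives
\begin{align}
(\log\Gamma)'(r+\tfrac12)=\log r+\frac1{24r^2}+O(r^{-4}),\qquad(\log\Gamma)''(r+\tfrac12)=\frac1r+O(r^{-3}).
\end{align}
Hence $F'(z_0)\to-T/24$ and $F''(z_0)\to0$. Since $h(z)=z^3/3+O(z^4)$ and $N\sum_k(z_0+k)^{-3}\to T/2$, we get $G_N\to G$ locally uniformly.

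For domination we use
\begin{align}
\frac d{d\rho}\Re h(\rho e^{i\varphi})=\frac{\rho^2(\cos3\varphi+\rho\cos2\varphi)}{|1+\rho e^{i\varphi}|^2}.
\end{align}
It shows that $\Re h\le-c\rho^3/(1+\rho)$ for $\varphi=\pm\pi/3$, and $\Re h\ge c\rho^3/(1+\rho)$ for $\varphi=\pm4\pi/5$, with some $c>0$. Keep only the terms with $k\le z_0$, and recall that $N$ is of order $z_0^2$. The real part of $N\sum_kh$ is then at most $-c'|\zeta|^2\min(|\zeta|,z_0)$ on the first contour, and at least $c'|\zeta'|^2\min(|\zeta'|,z_0)$ on the second. All other terms in the exponents are $O(1+|\zeta|^2+|\zeta'|^2)$. For large $N$ the integrand is therefore bounded by $Ce^{-|\zeta|^2-|\zeta'|^2}/|\zeta-\zeta'|$, which is integrable.\qed

\section{Proof of Lemma~\ref{lemairy}}\label{C}
We use a capacity estimate. For functions on $\{1,2,\dots\}$ let
\begin{align}
\D_t(f,f')=\sum_{j<k}c_{jk}(t)(f_j-f_k)(f_j'-f_k'),\qquad\D_t(f)=\D_t(f,f).
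\end{align}
Let $\chi$ be supported in $\{1,\dots,L\}$, with $0\le\chi\le1$. Let $w_j(t)$ be the expectation of $\chi_{I(\tau)}$ for the chain started from $j$ at time $t$ and killed on leaving $\{1,\dots,L\}$. Then $w_i(s)\le1-q_L(i;s,\tau)$ and $w(\tau)=\chi$. The rates are symmetric, so the backward equation gives
\begin{align}
-\frac d{dt}\|w-\chi\|^2=-2\D_t(w)+2\D_t(\chi,w)\le\frac12\D_t(\chi).
\end{align}
Consequently $q_L(i;s,\tau)\le1-\chi_i+\big(\frac12\int_s^\tau\D_t(\chi)dt\big)^{1/2}$.

Take $\chi_j=\max(j^{-\delta}-(L+1)^{-\delta},0)$ with $0<\delta\le1$. Then
\begin{align}
\D_t(\chi)\le\delta^2\mathcal S_t,\qquad\mathcal S_t=\sum_{j<k}c_{jk}(t)(k-j)^2j^{-2-2\delta}.
\end{align}
We claim that $\E\mathcal S_t\le C/\delta$. This gives $\lim_L\E q_L\le1-i^{-\delta}+C\sqrt\delta$, and the lemma follows on letting $\delta\to0$.

By stationarity the claim concerns only the Airy point process. Its kernel $K_{\Ai}(x,y)=\int_0^\infty\Ai(x+z)\Ai(y+z)dz$ is an orthogonal projection. Let $\rho_1,\rho_2$ be its correlation functions, and let $\#B$ be the number of points in a set $B$. Write $\E^{x,y}$ for the reduced Palm expectation. Then
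\begin{align}
\E\mathcal S_t=\iint_{y<x}\frac{\rho_2(x,y)}{4\sinh^2(\gamma(x-y)/2)}\,\E^{x,y}\Big[\frac{(1+\#(y,x))^2}{(1+\#(x,\infty))^{2+2\delta}}\Big]dx\,dy.
\label{palm}
\end{align}
Put $d=x-y$ and $\omega=(1+y_-)^{1/2}$, where $y_\pm=\max(\pm y,0)$. The function $\rho_1(x)=\int_x^\infty\Ai^2$ is decreasing, and the standard asymptotics of $\Ai$ give
\begin{align}
\rho_1(x)\le C(1+x_-)^{1/2}e^{-x_+},\qquad1+\int_x^\infty\rho_1\ge c(1+x_-)^{3/2},\qquad\int_y^\infty(\Ai')^2\le C\omega^3.
\end{align}
The function $\rho_2(x,y)$ is the Gram determinant of $\Ai(x+\cdot)$ and $\Ai(y+\cdot)$ in $L^2(0,\infty)$. It is unchanged if the second vector is replaced by the difference of the two. Hence
\begin{align}
\rho_2(x,y)\le C\rho_1(x)\,\omega\min(1,\omega^2d^2).
\end{align}

The Palm process is determinantal, and its kernel is $K_{\Ai}$ minus a projection of rank at most two~\cite{ST}. Under it, $\#B$ is a sum of independent Bernoulli variables~\cite{HKPV}, with mean between $\int_B\rho_1-2$ and $\int_B\rho_1$. By the Cauchy-Schwarz inequality and Chernoff's bound, the Palm expectation in~\eqref{palm} is at most
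\begin{align}
C(1+\omega d)^2(1+x_-)^{-3-3\delta}.
\end{align}
Now use $\min(1,\omega^2d^2)(1+\omega d)^2\le4\omega^2d^2$, together with $\omega^2\le(1+x_-)(1+d)$ and $d^2/\sinh^2(\gamma d/2)\le Ce^{-\gamma d/2}$. Integrating over $d$ first, we obtain
\begin{align}
\E\mathcal S_t\le C\int_\R\rho_1(x)(1+x_-)^{-3/2-3\delta}dx\le C\int_\R e^{-x_+}(1+x_-)^{-1-3\delta}dx\le\frac C\delta.
\end{align}
This proves the claim.\qed

\end{document}
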